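\documentclass{amsart}
\usepackage{amsmath,amssymb,booktabs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\sm}{\smallsetminus}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title[Convex presentations in genus two]{The translation surfaces of genus two with no convex presentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We complete the classification of genus two translation surfaces with no convex, or no strictly convex, presentation. In $\HH(1,1)$, outside the eigenform loci $\EE_4,\EE_9,\EE_{16}$, exactly $44$ orbits have no strictly convex presentation, and we list them. Exactly one of them has no convex presentation. Inside these three loci, a surface has a convex presentation if and only if it has a one-cylinder presentation. This answers a question of Leli\`evre and Weiss. We also extend their finiteness theorem to all hyperelliptic components.
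\end{abstract}

\maketitle

A {\em convex presentation} of a translation surface is a single convex polygon from which the surface is obtained by gluing edges in pairs by translations. It is {\em strictly convex} if all its angles are less than $\pi$. Veech \cite{Veech} found the first surfaces with no convex presentation. The existence of either kind of presentation is invariant under $G=\SL_2(\R)$ and under rescaling. We count $G$-orbits up to rescaling.

Leli\`evre and Weiss \cite{LW} determined which surfaces in $\HH(2)$ have such presentations. In $\HH(1,1)$ they showed that the surfaces with no strictly convex presentation are those of $\EE_{4,9,16}=\EE_4\cup\EE_9\cup\EE_{16}$, together with finitely many orbits of arithmetic surfaces. Here $\EE_{d^2}$ is the locus of primitive degree $d$ torus covers, and {\em arithmetic} means affinely equivalent to a square-tiled surface. Their finiteness proof rests on \cite{EMM} and gives no bound. They found three of the exceptional orbits and asked for the full list. We give that list.

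Let $M\in\HH(1,1)$ be arithmetic, and let $\Lambda\subset L$ be its lattices of absolute and relative periods. The {\em type} of $M$ is the triple $(d,n,\iota)$, where $d$ is the degree of $M\to\R^2/\Lambda$, $n=[L:\Lambda]$, and $\iota$ is the number of {\em integer} Weierstrass points, that is, those with the same image in $\R^2/L$ as the singularities. Thus $M\in\EE_{d^2}$, and $M$ is tiled by $dn$ squares when $L=\Z^2$. The invariant $\iota$ goes back to Kani \cite{Kani} and Hubert--Leli\`evre \cite{HL}.

\begin{thm}\label{thm: strict}
A surface in $\HH(1,1)$ has no strictly convex presentation if and only if it belongs to $\EE_{4,9,16}$ or is arithmetic of one of the following types:
\begin{equation}\label{eq: list}
\begin{array}{ccl@{\qquad\quad}ccl}
\toprule
n&\iota&d&n&\iota&d\\
\midrule
1&0&6,8,10,12,16&3&1&5,7\\
1&1&5,7,9,11,13,15&3&2&6,12\\
1&2&6,8,10,12,14,16,20&3&3&5,7,9,11\\
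1&3&7,9,11,\ldots,23,25&5&1&5\\
2&0&5,6,7,8,9,10&5&3&7\\
\bottomrule
\end{array}
\end{equation}
Each of these $44$ types consists of exactly one $G$-orbit.
\end{thm}

The largest of these exceptions has $36$ squares. For presentations which need not be strictly convex the answer is shorter.

\begin{thm}\label{thm: convex}
\begin{enumerate}
\item[(i)] In $\HH(1,1)\sm\EE_{4,9,16}$ exactly one $G$-orbit has no convex presentation, namely the one of type $(6,1,0)$.
\item[(ii)] A surface in $\EE_{4,9,16}$ has a convex presentation if and only if it has a one-cylinder presentation. For an arithmetic surface this fails exactly when $d\in\{2,4\}$, $n$ is odd and $\iota=0$.
\end{enumerate}
\end{thm}

Assertion (ii) sharpens the result of \cite{LW} that almost every surface in $\EE_{4,9,16}$ has no convex presentation. Together with \cite[Theorem 1]{LW}, Theorems \ref{thm: strict} and \ref{thm: convex} settle both problems in genus two. In higher genus, strictly convex presentations occur only in hyperelliptic components. There, a theorem of Apisa \cite{Apisa} quickly gives the following statement, which we do not make effective.

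\begin{thm}\label{thm: higher}
Let $\HH$ be a hyperelliptic component in genus $g\geq3$. Outside finitely many closed $G$-orbits and the torus covers of degree at most some $d_1(g)$, a surface in $\HH$ has no strictly convex presentation if and only if it is a translation cover, of degree greater than one, of a surface of genus at least two.
\end{thm}

The proof of Theorem \ref{thm: strict} has three parts. In \S\S\ref{sec: splittings}--\ref{sec: orbits} we show that for $d\geq5$ the type determines the orbit. This statement is known as the parity conjecture. Duryev \cite{Duryev} proved it for $d\le5$, and for $d$ prime and $n$ large. We need it in all degrees, so we include a proof, which uses the splittings and moves of McMullen \cite{McMullen spin, McMullen dyn}. In \S\ref{sec: finding} we write down a strictly convex decagon of every type with $d\geq 5$ not listed in \eqref{eq: list}. In \S\ref{sec: small} we exclude the listed types, by means of a quadratic identity satisfied by the periods of a decagon. All of these computations are done by hand.

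\section{General remarks}\label{sec: general}

We will use the following two results.

\begin{thm}[Leli\`evre--Weiss {\cite[Theorem 2]{LW}}]\label{thm: LW}
No surface in $\EE_{4,9,16}$ has a strictly convex presentation. Every non-arithmetic surface in $\HH(1,1)\sm\EE_{4,9,16}$ has one.
\end{thm}

\begin{thm}[Duryev {\cite[\S1]{Duryev}}]\label{thm: Duryev}
For $d\in\{2,3,4\}$ and $n\geq2$, the arithmetic surfaces with invariants $d,n$ form one orbit if $n$ is even and two if $n$ is odd. There is only one orbit with $d\le4$ and $n=1$, and it has $d=4$.
\end{thm}

Unless we say otherwise, torus covers are normalized so that $\Lambda=\Z^2$, and then their area is $d$. We write $M\sim M'$ if $M'\in\GL_2(\Z)M$. This relation preserves types and both kinds of convexity. The determinant of two vectors is denoted by $a\wedge b$. For rational numbers, $x\mid y$ means $y\in x\Z$, and $\gcd$ is the positive generator of the group they generate. By the Chinese remainder theorem, if $z\neq0$ then
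\begin{equation}\label{eq: crt}
\gcd(x+jy,z)=\gcd(x,y,z)\quad\text{for some }j\in\Z.
\end{equation}

If $n$ is even then $\iota=0$. Indeed, a path from a singularity to an integer Weierstrass point, continued by its image under the hyperelliptic involution, joins the two singularities and has holonomy in $2L$. This gives $L=\Lambda+2L$, so $n$ is odd.

The next two sections prove:

\begin{prop}\label{prop: orbits}
Let $d\geq5$. The types which occur are $(d,n,0)$ for $n$ even, and $(d,n,\iota)$ for $n$ odd, $0\le\iota\le3$ and $\iota\equiv d \bmod 2$, except that $(5,1,3)$ does not occur. Each of them is a single $G$-orbit.
\end{prop}

A strictly convex presentation in $\HH(1,1)$ is a centrally symmetric decagon with opposite edges identified \cite[\S1]{LW}. By a {\em decagon} we will mean a convex polygon of this form, possibly with angles equal to $\pi$. We list its edge vectors counterclockwise as $e_1,\ldots,e_5$, and put $e_{j+5}=-e_j$. The $e_j$ generate $L$, and the $e_j+e_{j+1}$ generate $\Lambda$. Call $e_j$ {\em even} if $e_j\in2L$. The Weierstrass points are the center and the midpoints of the edges. Hence, if $\nu$ of $e_1,\ldots,e_5$ are even, then
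\begin{equation}\label{eq: nu}
\iota\in\{\nu,\nu+1\}.
\end{equation}
In view of Proposition \ref{prop: orbits}, this determines $\iota$.

\section{Splittings and reduced cylinders}\label{sec: splittings}

In this section and the next, all surfaces are arithmetic. Let $\Lambda_1,\Lambda_2$ be lattices with $\Lambda_1+\Lambda_2=\Z^2$, and suppose the segment $(0,v]$ meets neither. Slit the tori $\R^2/\Lambda_i$ along $[0,v]$ and glue them crosswise. We denote the result by $X(\Lambda_1,\Lambda_2,v)$, and call this description a {\em splitting}. The covolumes $A_i$ of the $\Lambda_i$ add up to $d$, and $L=\Z^2+\Z v$. The {\em slit length} $\ell$ is the $\gcd$ of the coordinates of $v$, and $\theta_i$ is the positive generator of $v\wedge\Lambda_i$. In a suitable basis of $\Z^2$,
\begin{equation}\label{eq: slit coords}
v=(\ell,0),\qquad \Lambda_i=\langle (W_i,0),(\tau_i,H_i)\rangle,\qquad \theta_i=\ell H_i<A_i .
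\end{equation}

A cylinder is {\em simple} if each of its boundary components is one saddle connection. The {\em index} of a cylinder with waist class $\alpha\in H_1(M;\Z)$ is the positive generator of $\hol(\alpha)\wedge\hol(\alpha^\perp)$. A simple cylinder of index $1$ is called {\em reduced}. If $a$ is primitive in $\Lambda_1$ and $0<|a\wedge v|<A_1$, then the first torus contains a simple cylinder with waist vector $a$ and area $A_1-|a\wedge v|$, whose index generates $a\wedge\Lambda_2$. The same holds with the tori exchanged.

There are four cylinder diagrams in $\HH(1,1)$. In two of them no cylinder is simple, but some saddle connection lies on both sides of one cylinder, and joining its two copies gives a transverse simple cylinder. So simple cylinders always exist. In the other two diagrams, a simple cylinder $C$ is attached to a wider cylinder along one saddle connection on each side. The parallelogram between these two saddle connections, together with $C$, is a slit torus, and so is its complement. Making $C$ horizontal, we get a splitting
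\begin{equation}\label{eq: horizontal}
\Lambda_i=\langle(w_i,0),(T_i,s_i)\rangle,\qquad v=(t,h),\qquad 0<h\le\min(s_1,s_2),
\end{equation}
in which $C$ has area $w_1(s_1-h)$ and index $w_1s_2$. Put
$$X(s;t,h)=X\bigl(\Z\times s\Z,\ w\Z\times\Z,\ (t,h)\bigr),\qquad\text{where } w=d-s.$$
For this splitting $\theta_1=\gcd(h,st)$ and $\theta_2=\gcd(t,wh)$. If $C$ is reduced, a shear shows that $M\sim X(s;t,h)$, where $0<h\le1$ and $s-h$ is the area of $C$. Applying reflections and a shear, we also have
\begin{equation}\label{eq: symmetries}
X(s;t,h)\sim X(s;-t,h)\sim X(s;t+wh,h)\sim X(w;h,t).
\end{equation}

\begin{prop}\label{prop: move}
Suppose $\Lambda_i=\langle a_i,b_i\rangle$, where
$$0<a_1\wedge v\le a_1\wedge b_1,\qquad 0<v\wedge a_2\le b_2\wedge a_2 .$$
Let $u\in\Z(a_2-a_1)$ satisfy $a_1\wedge(v+u)>0$ and $(v+u)\wedge a_2>0$. Then adding $u$ to each of $b_1,b_2,v$ does not change the surface.
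\end{prop}

\begin{proof}
The $i$th slit torus consists of a parallelogram with sides $a_i,v$, and a cylinder, possibly of height zero, with waist vector $a_i$ and crossing vector $b_i-v$. The two parallelograms form an annulus. Its universal cover is the region between a broken line with steps alternately $a_1$ and $-a_2$, and the translate of this line by $v$. The broken line is invariant under translation by $u$. So the annulus, the cylinders and their gluings are unchanged.
\end{proof}

There are two main special cases. In \eqref{eq: horizontal}, we may add the same multiple of $w_3=w_1+w_2$ to $t,T_1$ and $T_2$. We call this a {\em twist}. Taking instead $a_1=(1,0)$ and $a_2=(0,1)$, we find that for $0<h\le s$, $0<t\le w$ and any integer $r\in(-h,t)$,
\begin{equation}\label{eq: transfer}
X(s;t,h)=X(s+r;t-r,h+r).
\end{equation}

The following descent is modelled on the reduction of prototypes in \cite{McMullen spin}.

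\begin{prop}\label{prop: reduced}
Every arithmetic surface in $\HH(1,1)$ has a reduced cylinder.
\end{prop}

\begin{proof}
Take a simple cylinder of least index $c=w_1s_2$, with splitting \eqref{eq: horizontal}, and put $\Delta=T_2s_1-T_1s_2$. Twist $j$ times, and let $a=(T_2+jw_3+iw_2,s_2)$, a primitive vector of the new $\Lambda_2$. Then $a\wedge\Lambda_1$ is generated by
$$c'=\gcd\bigl(c,\ \Delta+jw_3(s_1-s_2)+iw_2s_1\bigr).$$
For fixed $j$, the numbers $a\wedge v$ form a progression with difference $hw_2\le A_2$. It avoids $0$ if $hw_2=A_2$, since $v\notin\Lambda_2$. So $|a\wedge v|<A_2$ for two consecutive values of $i$.

For these values we claim that $c'=c$. If $a\wedge v\ne0$, there is a simple cylinder of index $c'$. If $a\wedge v=0$, take a basis of $\Lambda_1$ consisting of a vector parallel to $v$ and a vector $a'$. Then $a'$ is the waist vector of a simple cylinder whose index divides $a\wedge a'=\pm c'$. In both cases the claim follows from the minimality of $c$.

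Hence $c$ divides $w_2s_1$, $\Delta$ and $w_3(s_1-s_2)$, and so also $A_1-A_2$ and $A_1A_2$. A prime factor of $c$ would divide $\Delta$ and all four products $w_is_j$, contrary to $\Lambda_1+\Lambda_2=\Z^2$.
\end{proof}

Call a splitting {\em coprime} if $\Lambda_1\wedge\Lambda_2$ generates $\Z$. The splitting $X(s;t,h)$ is coprime. Conversely:

\begin{prop}\label{prop: coprime}
Given a coprime splitting of $M$ and an integer $j\geq1$ prime to $A_1A_2$, some element of $\GL_2(\Z)$ takes the splitting to the form $X(A_1;t,j\theta_1)$. If $j\theta_1<A_1$, then $M$ has a reduced cylinder of area $A_1-j\theta_1$. The same holds with the tori exchanged.
\end{prop}

\begin{proof}
In the coordinates \eqref{eq: slit coords}, let $a=(j\tau_1+pW_1,jH_1)\in\Lambda_1$. Then $a\wedge\Lambda_2$ is generated by $jH_1W_2$ and $j(\tau_1H_2-\tau_2H_1)+pW_1H_2$. By \eqref{eq: crt} we can choose $p$ so that $a\wedge\Lambda_2=\Z$. In particular $a$ is primitive in $\Z^2$. We have $|a\wedge v|=j\theta_1$, so it remains to move $a$ to $(1,0)$ and apply a shear.
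\end{proof}

\section{The type determines the orbit}\label{sec: orbits}

We now prove Proposition \ref{prop: orbits}. Throughout, $d\geq5$.

\subsection{The case $n=1$}
For positive integers with $x+y+z=d-1$, put $T(x,y,z)=X(x+1;z,1)$. By \eqref{eq: symmetries}, a surface with a reduced cylinder of area $x$ is equivalent to some $T(x,y,z)$. By \eqref{eq: symmetries} and \eqref{eq: transfer},
$$T(x,y,z)\sim T(x,z,y),\qquad T(x,y,z)\sim X(y+z;1,z)=T(y,x,z),$$
so the entries may be permuted.

The surface $T(x,y,z)$ has a horizontal cylinder of circumference $1$ and height $x$, and one of height $1$. Each contains two antipodal Weierstrass points at mid-height. The other two are the midpoints of saddle connections of lengths $y$ and $z$. Therefore $\iota$ is the number of even entries.

\begin{prop}\label{prop: odd}
If $x,z$ are odd and $z\geq3$, then $T(x,1,z)\sim T(x+2,1,z-2)$.
\end{prop}

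\begin{proof}
We have $T(x,1,z)\sim X(x+1;-1,1)$, with $w=z+1$. Apply Proposition \ref{prop: move} with
$$a_1=(1,0),\quad b_1=(0,x+1),\quad a_2=(-w,2),\quad b_2=(0,1),$$
and $u=\frac{w-4}{2}(a_2-a_1)$. The new covolumes are $d-4$ and $4$. In the basis $a_1,a_2/2$ of $\Z^2$, the new splitting is
$$X\bigl(\Z\times(d-4)\Z,\ \langle(0,2),(2,\tau)\rangle,\ (1,z-2)\bigr).$$
Since $d$ is even and the two lattices generate $\Z^2$, we may take $\tau=1$. The map $(\xi,\eta)\mapsto(\xi,(d-4)\xi-\eta)$ preserves both lattices and sends the slit to $(1,x)$. This is the splitting which the same construction gives for $T(z-2,1,x+2)$.
\end{proof}

Now write $M\sim T(x,y,z)$ with $x\le y\le z$, where $z$ is the largest area of a reduced cylinder in $M$. Proposition \ref{prop: coprime} gives a reduced cylinder of area $y+z-\gcd(y,z)$. Hence $y\mid z$, and likewise $x\mid z$.

Suppose $y\geq3$. By \eqref{eq: transfer}, $M\sim X(x+2;z-1,2)$, and here $\theta_2=\gcd(z-1,2y)=\gcd(z-1,2)$. This gives a reduced cylinder of area $y+z-1-\theta_2$. So $y=3$, $z$ is odd, $x\in\{1,3\}$ and $\iota=0$. If $x=3$, the same splitting has odd covolumes $5$ and $z+2$, and $\theta_1=2$. Proposition \ref{prop: coprime} with $j=2$ then gives a reduced cylinder of area $1$. In either case $M$ is equivalent to a triple of odd numbers containing $1$. By Proposition \ref{prop: odd}, $M\sim T(1,1,d-3)$, contradicting the maximality of $z$.

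Thus $M\sim T(1,1,d-3)$, which has $\iota\le1$, or else $y=2$ and $z$ is even. In the second case $\iota\geq2$, $d\geq6$, and $x\in\{1,2\}$ is determined by the parity of $d$. So the type determines the equivalence class. The classes are represented by $T(d-3,1,1)$ and, for $d\geq6$, by $T(d-5,2,2)$. Both are fixed by $(\xi,\eta)\mapsto(w\eta-\xi,\eta)$, which has determinant $-1$. Hence each class is one $\SL_2(\Z)$-orbit.

\subsection{Twisting when $n\geq2$}
Suppose $M\sim X(s;t,h)$ with $0<h\le1$. Write $h=k/n$, so that $\gcd(nt,k,n)=1$, and put
$$\omega=\gcd\bigl(wh,(w+1)(1-h)\bigr),\qquad \theta=\gcd(t,\omega).$$
A twist followed by the shear $(\xi,\eta)\mapsto(\xi-\eta,\eta)$ adds $w+1-h$ to $t$. Together with \eqref{eq: symmetries}, this gives
\begin{equation}\label{eq: omega}
X(s;t,h)\sim X(s;\pm t+j\omega,h)\qquad(j\in\Z),
\end{equation}
where only the change of sign uses a reflection. Note that $n\omega$ divides $k(n-k)$. In particular $\omega\le n/4$ if $h<1$.

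The integer $n\theta=\gcd(nt,wk,(w+1)(n-k))$ is prime to $n$. So none of its prime factors divides both $k$ and $n-k$. Separating those which divide $k$, we get a factorization into coprime integers
\begin{equation}\label{eq: rho delta}
n\theta=\rho\delta,\qquad \rho\mid\gcd(k,w+1),\qquad \delta\mid\gcd(n-k,w),
\end{equation}
with $\rho/n=\gcd(\theta,h)<1$.

\begin{prop}\label{prop: twist}
\begin{enumerate}
\item[(a)] $M$ has a coprime splitting with covolumes $s,w$, slit length $\rho/n$, and $\theta_2=\theta$.
\item[(b)] $M$ has a coprime splitting with covolumes $s,w$, slit length dividing $q\rho/n$, and $\theta_2$ equal to
$$\theta'=\gcd\bigl(\theta,\ w_3(s_2-q\rho/n)\bigr),\qquad w_3=s/s_1+w/s_2 .$$
Here we can take $(q,s_1,s_2)=(1,1,1)$, except in a case in which $s$ and $w$ are both even. In that exceptional case we can take $(1,2,1)$ or $(1,1,2)$ as we please, and also $(2,1,1)$ if $2\rho\le n$.
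\end{enumerate}
\end{prop}

\begin{proof}
For (a), use \eqref{eq: crt} and \eqref{eq: omega} to arrange that $\gcd(t,wh)=\theta$.

For (b), put the splitting of (a) in the form \eqref{eq: slit coords}. Coprimality gives $\gcd(W_i,\tau_i,H_i)=1$. Make a primitive vector $(p,q)$ horizontal, where $q\rho\le n$. We obtain \eqref{eq: horizontal}, with a slit of height $q\rho/n$ and
$$s_i=\gcd(qW_i,\ q\tau_i-pH_i).$$
For $q=1$, a given prime divides $s_i$ for at most one residue class of $p$, and only if it divides $W_i$ but not $H_i$. So we can make $s_1=s_2=1$, unless both $W_i$ are even and both $H_i$ are odd. This is the exceptional case. In it, coprimality gives $\tau_1\not\equiv\tau_2\bmod2$, and by choosing $p$ modulo $4$ we can make $(s_1,s_2)$ either $(2,1)$ or $(1,2)$. With $q=2$ and $p$ odd we can make it $(1,1)$.

A twist fixes one generator of $v\wedge\Lambda_2$ and adds $w_3(s_2-q\rho/n)$ to the other. By \eqref{eq: crt}, some number of twists gives $\theta_2=\theta'$. The group generated by $\Lambda_1\wedge\Lambda_2$ has generators $w_1s_2$, $w_2s_1$ and $T_2s_1-T_1s_2$, and a twist adds $w_3(s_1-s_2)$ to the last. In each of our cases, a prime dividing the first two also divides $w_3(s_1-s_2)$. So coprimality is preserved.
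\end{proof}

From \eqref{eq: rho delta} we see that $n\theta'$ is prime to $n$, and that
\begin{equation}\label{eq: theta prime}
n\theta'=\rho'\delta',\qquad \rho'\mid\gcd(w+1,w_3s_2),\qquad\delta'\mid\delta .
\end{equation}

\subsection{Reduction when $n\geq2$}

\begin{prop}\label{prop: small cylinder}
$M\sim X(1;t,h)$ for some $t$ and some $0<h<1$.
\end{prop}

\begin{proof}
Let $X(s;t,h)$ correspond to a reduced cylinder of least area, and suppose $s\geq2$. We claim that $M$ has a coprime splitting with covolumes $s,w$ such that $\theta_2\notin\Z$ and
\begin{equation}\label{eq: descent}
\theta_2<s+1-2h .
\end{equation}

Let $h<1$. Then $\theta'\le\rho'(1-h)$. If the choice $(1,1,1)$ is available, \eqref{eq: theta prime} gives $\rho'\mid s-1$. Otherwise, for $s\geq4$ the choice $(1,2,1)$ gives $\rho'\mid s/2-1$, and for $s=2$ the choice $(1,1,2)$ gives $\rho'\mid3$. In each case \eqref{eq: descent} holds.

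Let $h=1$. Then the slit length is $1/n$. If $\theta_1<1$, use Proposition \ref{prop: coprime} to rewrite the splitting as $X(s;t',\theta_1)$. It has $\rho=1$, so Proposition \ref{prop: twist}(a) gives $\theta_2\le 1-\theta_1<s-1$. If $\theta_1=1$, then $n\mid s$. With the choice $(1,1,1)$ or $(1,2,1)$, the integer $n\theta'$ divides $w$ and $w_3(n-1)$, and hence $s(n-1)$. Being prime to $n$, it divides $(s/n)(n-1)$. So $\theta'<s/n\le s-1$, and the claim is proved.

By Proposition \ref{prop: coprime} there is a reduced cylinder of area $w-\theta_2$. Let $X(s^*;t^*,h^*)$ correspond to it, so that $w^*+h^*=s+\theta_2$, $w^*\geq2$ and $h^*<1$. Adding a multiple of $w^*h^*$, we may assume that $1-h^*<t^*<w^*$. Then $t^*$ and $w^*+1-h^*-t^*$ both lie in $(0,w^*)$, and by \eqref{eq: omega} they give equivalent surfaces. In each, the second torus contains a vertical reduced cylinder. The areas of these cylinders are $w^*-t^*$ and $t^*-1+h^*$. Their sum is $s+\theta_2-1<2(s-h)$, which contradicts minimality.
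\end{proof}

\begin{prop}\label{prop: big cylinder}
$M\sim X(d-1;t,h)$ for some $t$ and some $0<h\le1$.
\end{prop}

\begin{proof}
Suppose not. By Propositions \ref{prop: twist}(a) and \ref{prop: coprime},
\begin{equation}\label{eq: star}
\gcd(t,\omega)>1\quad\text{whenever } M\sim X(1;t,h),\ 0<h<1.
\end{equation}

{\em Step 1.} Take such a presentation, so that $w=d-1\geq4$. By Proposition \ref{prop: coprime} we may assume that $h$ is the slit length, so $\gcd(k,n)=1$. Since $\omega>1$, we have $n\geq5$ and $n+k\geq7$. Also
$$2\omega\le\tfrac32wh+\tfrac12(w+1)(1-h)<(w-1)(1+h).$$
So $t+\omega\Z$ has two consecutive elements in the interval $\bigl(1,1+(w-1)(1+h)\bigr)$. We claim that one of them, which we rename $t$, satisfies
\begin{equation}\label{eq: good t}
1+h\nmid2(t-1),\qquad\text{and if $d$ is even,}\quad 1+h\nmid3(t-1).
\end{equation}
Otherwise $n+k$ divides $2n\omega$ if $d$ is odd, and $6n\omega$ if $d$ is even. Now $\gcd(n+k,n\omega)$ divides $\gcd(n+k,k(n-k))$, which divides $2$. It can equal $2$ only if $k$ is odd and $w$ is even, so only for odd $d$. Thus $n+k\le6$, a contradiction.

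If $t\geq w$, replace $t$ by $2+(w-1)(1+h)-t$. This lies in $-t+\omega\Z$ and still satisfies \eqref{eq: good t}. We now have $1<t<w$, and \eqref{eq: transfer} gives $M\sim X(2;t-1,1+h)$. By \eqref{eq: good t}, this splitting has $\theta_1<1$, and for even $d$ its slit length is less than $1/2$.

{\em Step 2.} Rewrite the last splitting as $X(2;t',\theta_1)$ and apply Proposition \ref{prop: twist}(b). One of the choices $(1,1,1)$, $(2,1,1)$ is available. Then $\rho'\mid\gcd(d-1,d)=1$, so $\theta'=\delta'/n<1$. By Proposition \ref{prop: coprime},
$$M\sim X(d-2;t_2,h_2),\qquad h_2=k_2/n<1,\qquad k_2=\delta',\qquad \gcd(k_2,n)=1 .$$
Moreover $\gcd(nt_2,k_2)$ divides both $\delta$ and $2\rho$, so it divides $2$.

{\em Step 3.} The number $\omega_2$ attached to this presentation satisfies
$$n\omega_2=\gcd(2,n-k_2)\gcd(3,k_2).$$
Let $\mathcal T$ be the set of $\tau\in(0,1)$ with $1+\tau\in\pm t_2+\omega_2\Z$. We count the possible integers $n(1+\tau)$ in $(n,2n)$, recalling that $n\geq5$ and that $3\nmid nt_2$ if $3\mid k_2$. We find that $\mathcal T$ has at least two elements, unless $(n,k_2)=(5,3)$, when it has one.

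For $\tau\in\mathcal T$ we have $M\sim X(2;h_2,1+\tau)=X(1;1+h_2,\tau)$. All proper divisors of $1+h_2$ are less than $1$, so \eqref{eq: star} gives
$$1+h_2\ \mid\ \gcd\bigl((d-1)\tau,d(1-\tau)\bigr)\le n/4 .$$
This excludes $(n,k_2)=(5,3)$. It also shows that $1+h_2\mid d-\tau$, so $\mathcal T$ has at most one element. This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop: orbits}]
Choose $X(d-1;t,h)$ as in Proposition \ref{prop: big cylinder}, with $h=k/n$ minimal. Here $\omega=\gcd(h,2)\le1$. For each $\tau\in(0,1]\cap(t+\omega\Z)$ we have $M\sim X(1;h,\tau)$. By Propositions \ref{prop: twist}(a) and \ref{prop: coprime} and minimality, $h$ divides $(d-1)\tau$ and $d(1-\tau)$, and hence $d-\tau$. Therefore $t\equiv d\bmod\omega$. It follows that $\gcd(k,n)=1$ and $n\omega=\gcd(k,2)$. If $k\geq3$, then $n\geq4$, and two values of $\tau$ differ by $\omega<h$, which is impossible. Hence
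\begin{equation}\label{eq: normal form}
M\sim X(d-1;d,k/n),\qquad k\in\{1,2\},\quad\gcd(k,n)=1 .
\end{equation}
Since $\omega\mid2d$, this surface is $\SL_2(\Z)$-equivalent to its mirror image.

It remains to compute $\iota$ for odd $n$. The Weierstrass points of a splitting are the points $(v+\lambda)/2$ of the two tori, where $\lambda$ runs over the nonzero classes in $\Lambda_i/2\Lambda_i$. Such a point is integer exactly when $\lambda\equiv nv\bmod2\Z^2$. In \eqref{eq: normal form}, $nv\equiv(d,k)$, and $\lambda$ takes the values $(1,0),(0,d-1),(1,d-1)$ and $(1,0),(0,1),(1,1)$. For $k=1,2$ we get $\iota=2,0$ respectively if $d$ is even, and $\iota=1,3$ if $d$ is odd.
\end{proof}

\section{Constructing strictly convex decagons}\label{sec: finding}

\begin{prop}\label{prop: existence}
Every type with $d\geq5$ which occurs and is not listed in \eqref{eq: list} is the type of a strictly convex decagon.
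\end{prop}

\begin{proof}
First let $n\geq2$. Take positive integers with $\gcd(p,q,r)=\gcd(m,k,n)=1$, put $(x,y)=(m,k)/n$, and consider the edges
$$(x+p,y),\quad(r-x,1-y),\quad(x,y),\quad(-x,1-y),\quad(x-q,y).$$
They form a strictly convex decagon provided that
$$0<m<q(n-k),\qquad 0<rk-m<p(n-k).$$
It has $\Lambda=\Z^2$, $[L:\Lambda]=n$ and $d=2(p+q)+r$. For odd $n$, the edge $e_j$ is even exactly when $ne_j\in2\Z^2$. The parameters in Table \ref{table: families} give all the required types except $(11,2,0)$, $(8,3,2)$, $(10,3,2)$, $(15,3,3)$ and $(19,3,3)$. These five are in Table \ref{table: sporadic}.

Now let $n=1$. For positive integers $p,q$, the edges
$$(p,0),\quad(q+2,1),\quad(q+1,1),\quad(q,1),\quad(0,1)$$
give $\Lambda=L=\Z^2$ and $d=4p+3q+7$. There are three cases:
\begin{itemize}
\item $q$ even: $\iota=1$, and we get $d=17$ and all odd $d\geq21$;
\item $p,q$ odd: $\iota=0$, and we get $d=14,20,22$ and all even $d\geq26$;
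\item $p$ even, $q$ odd: $\iota=2$, and we get $d=18,24,26$ and all even $d\geq30$.
\end{itemize}
The remaining types are in Table \ref{table: sporadic}. In its last four rows, $e_3+e_4$, $e_4+e_5$ and $e_5-e_1$ generate $\Z^2$ independently of $j$.
\end{proof}

\begin{table}[ht]
$$\begin{array}{ccccll}
\toprule
(r,k,m)&n&q&p&d&\iota\ (n\text{ odd})\\
\midrule
(2,1,1)&2&3&\geq2&12,14,16,\ldots&\\
(3,1,1)&2&2&\geq3&13,15,17,\ldots&\\
(2,1,1)&\geq3&1&\geq1&6,8,10,\ldots&0\\
(3,1,1)&3&1&\geq2&9,11,13,\ldots&1\\
(3,1,1)&\geq4&1&\geq1&7,9,11,\ldots&1\\
(1,3,1)&\geq7&1&1&5&1\\
(4,1,2)&3&3&\geq2&14,16,18,\ldots&2\\
(2,2,2)&\text{odd}\geq5&1&\geq1&6,8,10,\ldots&2\\
(1,2,1)&3&3&\text{odd}\geq3&13,17,21,\ldots&3\\
(3,2,3)&3&5&\text{odd}\geq5&23,27,31,\ldots&3\\
(1,2,1)&\geq4&1&\text{odd}\geq1&5,9,13,\ldots&3\\
(3,2,1)&5&1&\text{odd}\geq3&11,15,19,\ldots&3\\
(3,2,3)&\geq7&1&\text{odd}\geq1&7,11,15,\ldots&3\\
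\bottomrule
\end{array}$$
\caption{Strictly convex decagons with $n\geq2$.}\label{table: families}
\end{table}

\begin{table}[ht]
$$\begin{array}{ll}
\toprule
(d,n,\iota)&e_1,\ldots,e_5\\
\midrule
(11,2,0)&(1,0),(2,1),(1,2),(0,1),(-2,1)\\
(8,3,2)&(2,0),(5,1),(3,1),(2,1),(0,1)\\
(10,3,2)&(4,0),(4,1),(3,1),(1,1),(0,1)\\
(15,3,3)&(2,0),(3,1),(3,2),(4,3),(0,2)\\
(19,3,3)&(4,0),(9,2),(8,2),(1,1),(0,1)\\
\midrule
(18,1,0)&(1,0),(2,1),(1,1),(0,1),(-1,2)\\
(24,1,0)&(1,0),(6,1),(5,1),(3,1),(0,1)\\
(19,1,1)&(2,0),(2,1),(1,1),(1,2),(0,1)\\
(22,1,2)&(2,0),(4,1),(3,1),(1,1),(0,1)\\
(28,1,2)&(2,0),(6,1),(5,1),(3,1),(0,1)\\
(27+8j,1,3)&(1,0),(6+2j,2),(4,2),(1,1),(0,1)\\
(29+8j,1,3)&(2,0),(5+2j,2),(4,2),(1,1),(0,1)\\
(31+8j,1,3)&(1,0),(4+2j,2),(1,1),(0,1),(-2,2)\\
(33+8j,1,3)&(2,0),(3+2j,2),(1,1),(0,1),(-2,2)\\
\bottomrule
\end{array}$$
\caption{The remaining decagons, with $j\geq0$. Here $L=\Z^2$, and the area is $dn=\sum_{i<i'}e_i\wedge e_{i'}$.}\label{table: sporadic}
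\end{table}

\section{Decagons of small area}\label{sec: small}

\begin{prop}\label{prop: nonexistence}
No strictly convex decagon has a type listed in \eqref{eq: list}.
\end{prop}

\subsection{A quadratic identity}
For any decagon define, with indices modulo $5$,
$$c_j=e_j\wedge e_{j+1},\qquad \gamma_j=e_{j-1}\wedge e_{j+1},\qquad \kappa=\sum c_j .$$
Its area is $A=\kappa+\sum\gamma_j$. The determinants of the absolute periods $f_j=e_j+e_{j+1}$ are
\begin{align*}
b_j&=f_{j-1}\wedge f_j=c_{j-1}+c_j+\gamma_j,\\
\alpha_j&=f_{j-1}\wedge f_{j+1}=c_j+\gamma_j+\gamma_{j+1}+\gamma_{j+3}=A-b_{j-1}-b_{j+2}.
\end{align*}
The Pl\"ucker relation for $e_{j-1},\ldots,e_{j+2}$ is $\gamma_j\gamma_{j+1}=c_{j-1}c_{j+1}+c_j\gamma_{j+3}$. Substituting it in $(b_j-c_{j-1})(b_{j+1}-c_{j+1})=(c_j+\gamma_j)(c_j+\gamma_{j+1})$ gives
\begin{equation}\label{eq: linear}
b_{j+1}c_{j-1}+\alpha_jc_j+b_jc_{j+1}=b_jb_{j+1}.
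\end{equation}
Summing over $j$, we obtain the identity $\sum b_jb_{j+1}=A\kappa$. Also $\sum b_j=A+\kappa$. Suppose that all $\beta_j=b_j-\lambda$ are non-negative, for some number $\lambda$. Then
\begin{equation}\label{eq: SR}
S:=\sum\beta_j=A+\kappa-5\lambda,\qquad R:=\sum\beta_j\beta_{j+1}=(A-2\lambda)(\kappa-2\lambda)+\lambda^2 .
\end{equation}
We also have
\begin{equation}\label{eq: R}
R=(\beta_1+\beta_3+\beta_5)(\beta_2+\beta_4)-\beta_1(\beta_4-\beta_5)-\beta_2\beta_5 .
\end{equation}
Indexing so that $\beta_5$ is smallest, we see that $0\le R\le S^2/4$. The upper bound is equivalent to
\begin{equation}\label{eq: bound}
(A-\kappa)^2\geq2\lambda(A+\kappa)-5\lambda^2 .
\end{equation}

\begin{prop}\label{prop: five}
If a decagon with no three of $e_1,\ldots,e_5$ parallel presents a surface in $\EE_{d^2}$, then $d\geq5$. If moreover $d\le7$, then $\kappa=2$ or $(d,\kappa)=(7,3)$.
\end{prop}

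\begin{proof}
All $\gamma_j$ are positive. Since $\Lambda=\Z^2$, the $b_j$ and $\kappa$ are positive integers, and $\kappa<d=A$. Take $\lambda=1$. If $\kappa=1$, then $S=d-4$ and $R=3-d$ cannot both be non-negative. The rest follows from \eqref{eq: bound}.
\end{proof}

In the rest of this section, decagons are strictly convex and arithmetic. We list sequences $b=(b_1,\ldots,b_5)$ up to rotation and reversal. The numbers $C_j=nc_j$ and $\Gamma_j=n\gamma_j$ are positive integers, with $C_{j-1}+C_j+\Gamma_j=nb_j$. The edge $e_j$ is even if and only if $C_{j-1},C_j,\Gamma_{j-1},\Gamma_{j+1}$ are all even. In particular, if $e_j$ and $e_{j+1}$ are both even, so are $nb_j$ and $nb_{j+1}$. Finally, $d$ and the $b_j$ are not all even, since the $f_j$ generate $\Z^2$.

\subsection{The case $n=1$}
We first show that a decagon with edges in $\Z^2$ and area at most $16$ is equivalent to the decagon
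$$P_{14}:\quad(1,0),\ (2,1),\ (1,1),\ (1,2),\ (0,1)$$
of area $14$. (The minimality of the area $14$ is known; see \cite{Simpson}.)

All $b_j$ are at least $3$. If $\kappa\geq7$, then $u=A-\kappa$ lies in $[5,9]$, while \eqref{eq: bound} gives $u^2-6u\geq39$, which is impossible. So we may assume that $c_1=\cdots=c_4=1$ and $c_5\le2$. Put $(p,q,r)=(\gamma_2,\gamma_3,\gamma_4)$. The Pl\"ucker relations give
$$\gamma_5=pq-1,\qquad\gamma_1=qr-1,\qquad(pq-1)(qr-1)=1+c_5q.$$
Up to reversal, the solutions for $c_5=2$ are $(2,1,4)$, $(1,2,3)$, $(1,4,1)$, with areas $17,18,18$. For $c_5=1$ they are $(2,1,3)$, $(1,2,2)$, $(1,3,1)$, and all give $P_{14}$.

Since $P_{14}$ has type $(14,1,0)$, the listed types with $d\le16$ are excluded. Now put $\sigma_j=\sum_{i=1}^5|e_i\wedge e_j|\geq4$. Doubling $e_j$ adds $\sigma_j$ to the area, and doubling both $e_i$ and $e_j$ adds $\sigma_i+\sigma_j+|e_i\wedge e_j|\geq9$. For $P_{14}$ we have $\sigma=(5,7,4,7,5)$.

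A decagon of type $(20,1,2)$ has an even edge. Halving it must give $P_{14}$, but no $\sigma_j$ equals $6$. A decagon of type $(d,1,3)$ with $d\le25$ has two even edges, and halving both must give $P_{14}$. Since $d$ is odd, the only possibility is $(2,0),(2,1),(1,1),(1,2),(0,2)$. This decagon has $n=5$.

\subsection{The case $n=5$}
Here $d\in\{5,7\}$. We use Proposition \ref{prop: five} and take $\lambda=1$.

If $\kappa=2$ then $R=1$, so $b=(2,2,1,d-4,1)$. Equations \eqref{eq: linear} for $j=1,2,5$ give, for some integer $k$,
$$C_1=2k,\qquad C_2+C_3=C_4+C_5=5-k,\qquad C_3+C_4=(d-4)k .$$
For $d=5$ this forces $C=(4,2,1,1,2)$ and $\Gamma=(4,4,2,3,2)$. Then $e_1,e_2$ are even and $\iota=3$. For $d=7$ it forces $C=(2,3,1,2,2)$ or $(2,2,2,1,3)$. Since $b_3$ and $b_5$ are odd, at most one edge is even, and $\iota=1$.

If $(d,\kappa)=(7,3)$ then $S=5$ and $R=6$. By \eqref{eq: R}, $b$ is $(3,4,1,1,1)$, $(2,4,2,1,1)$ or $(2,3,3,1,1)$. We have $C_3+\alpha_4C_4+C_5=5$, with $\alpha_4=3,3,2$ respectively. In the first two cases $C_3=C_4=C_5=1$, so only $e_2$ can be even. In the third case, $C_4$ and one of $C_3,C_5$ equal $1$. Two even edges would then be $e_2$ and a neighbor, which is impossible because $b_2$ is odd. So again $\iota=1$.

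\subsection{The cases $n=2,3$}
Suppose first that some $b_j$ equals $1$, say $b_2=1$. Then $n=3$ and $C_1=C_2=\Gamma_2=1$. In coordinates with $L=\Z^2$, the edges are
$$(1,0),\ (1,1),\ (0,1),\ (-p,q),\ (-r,s),$$
where $p,q,r,s$ and $qr-ps$ are positive. Since $\Lambda$ is generated by $(2,1)$ and $(1,2)$, we have $p-q\equiv s-r\equiv1\bmod3$. The area is
$$3d=3+2(p+q+r+s)+(qr-ps).$$
If $e_4$ or $e_5$ is even, then $d$ is odd. Hence $\iota\ne2$. If both are even, then either $(p,q,r,s)=(2,4,4,2)$ and $d=13$, or $p+q+r+s\geq14$ and $3d\geq35$. So $\iota=3$ implies $d>11$. If $d\le7$, then $p+q+r+s\le8$. This leaves $(2,1,3,1)$, $(1,3,1,2)$ and $(1,3,3,1)$, with $d=6,6,9$. Thus no listed type occurs.

Now suppose that all $b_j\geq2$ and $d\le12$, and take $\lambda=2$. The inequalities $S\geq0$, $0\le R\le S^2/4$ and $\kappa<d$ leave only
$$(d,\kappa)=(8,3),\ (10,4),\ (11,4),\ (12,4),\ (12,5),$$
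with $(S,R)=(1,0),(4,4),(5,4),(6,4),(7,12)$ respectively. None of these pairs satisfies the same inequalities for $\lambda=3$. So we may assume $\beta_5=0$, and \eqref{eq: R} becomes
\begin{equation}\label{eq: path}
(\beta_1+\beta_3)(\beta_2+\beta_4)-\beta_1\beta_4=R .
\end{equation}

For $n=2$ we must exclude $d=8$ and $d=10$. If $d=8$, then $b=(3,2,2,2,2)$, and \eqref{eq: linear} gives $2C_3+3C_4+2C_5=8$. This has no solution in positive integers. If $d=10$, then $b$ is $(4,4,2,2,2)$ or $(3,4,3,2,2)$. The first is excluded because its entries are all even. For the second, \eqref{eq: linear} with $j=4$ gives $C_3=C_4=C_5=1$, and then $j=3$ gives $2C_2=5$.

For $n=3$ we must exclude $(11,3,3)$ and $(12,3,2)$. Table \ref{table: small} lists the sequences $b$ given by \eqref{eq: path}, omitting the all-even sequence $(4,4,2,4,2)$ for $d=12$. For each, it gives the positive integer solutions $C$ of \eqref{eq: linear}, up to symmetries of $b$. For example, when $b_4=b_5=2$, one first solves $2C_3+\alpha_4C_4+2C_5=12$, and the equations for $j=3,5$ then determine $C_2$ and $C_1$. For $d=11$ there is always exactly one even edge, and for $d=12$ there is none. By \eqref{eq: nu}, this completes the proof of Proposition \ref{prop: nonexistence}.\qed

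\begin{table}[ht]
$$\begin{array}{cccccc}
\toprule
d&\kappa&b&C&\Gamma&\text{even edges}\\
\midrule
11&4&(3,3,3,4,2)&(2,3,3,2,2)&(5,4,3,7,2)&e_1\\
11&4&(4,4,2,3,2)&(4,3,1,2,2)&(6,5,2,6,2)&e_5\\
11&4&(3,6,2,2,2)&(6,2,2,1,1)&(2,10,2,3,4)&e_2\\
11&4&(3,3,5,2,2)&(3,4,2,2,1)&(5,2,9,2,3)&e_3\\
11&4&(4,3,4,2,2)&(2,5,1,2,2)&(8,2,6,3,2)&e_1\\
\midrule
12&4&(3,6,2,3,2)&(3,4,1,1,3)&(3,11,1,7,2)&\text{none}\\
12&5&(3,5,5,2,2)&(5,5,3,1,1)&(3,5,7,2,4)&\text{none}\\
12&5&(4,5,4,2,2)&(5,5,2,1,2)&(5,5,5,3,3)&\text{none}\\
12&5&(5,6,2,2,2)&\text{no solution}&&\\
12&5&(3,6,4,2,2)&\text{no solution}&&\\
\bottomrule
\end{array}$$
\caption{Decagons with $n=3$, $d\in\{11,12\}$ and all $b_j\geq2$.}\label{table: small}
\end{table}

\section{Proof of Theorem \ref{thm: strict}}

By Theorem \ref{thm: LW} it suffices to treat arithmetic surfaces with $d\geq5$. By Proposition \ref{prop: orbits}, each type is one orbit and every type in \eqref{eq: list} occurs. So a surface has a strictly convex presentation if and only if some strictly convex decagon has its type. Now apply Propositions \ref{prop: existence} and \ref{prop: nonexistence}.\qed

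\section{Proof of Theorem \ref{thm: convex}}

We allow arbitrary convex polygons here, including those with vertices at regular points of the surface.

\begin{prop}\label{prop: dichotomy}
If $M\in\EE_{d^2}$ has a convex presentation, then either $M$ has a one-cylinder presentation, or it is presented by a decagon with no three of $e_1,\ldots,e_5$ parallel.
\end{prop}

\begin{proof}
Group the edges of the polygon into maximal straight sides. Each side is glued to the opposite one by an interval exchange. Suppose first that all these exchanges are rotations. After merging adjacent edges which are glued by the same translation, each side has at most two edges, and centrally opposite edges are identified. Such a polygon gives a surface in $\HH(1,1)$ only if it has ten edges. This is the second alternative.

Otherwise, some side has three edges whose order is changed by an odd permutation. Let $M'$ be the surface obtained by gluing this side by a single translation instead. We claim that $M'$ is a torus.

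The chords joining the midpoints of paired edges are closed curves which span the homology modulo $2$. Chords from different pairs of sides cross once. Chords from the same pair of sides cross exactly when their order is inverted. Let $a,b,c$ be the chords of our three edges. Then $(a+b)\cdot(a+c)=1$, so $a+b$ and $a+c$ span a nondegenerate plane $V\subset H_1(M;\Z/2)$. The chords of the other sides lie in $V^\perp$. Together with the projection of $a$ to $V^\perp$, they have the same intersection matrix as the chords of $M'$. This matrix therefore has rank at most $2$, proving the claim.

So $M$ is obtained from the flat torus $M'$ by cutting along a segment $I$ and regluing by a nontrivial interval exchange. The two banks of $I$ are paths in $M$ which traverse the same edges in different orders. Hence they repeat a vertex. It follows that $I$ is parallel to a nonzero absolute period, so its direction is periodic on $M$, and therefore on $M'$. The complement in $M'$ of the closed leaf containing $I$ is a cylinder of full area in $M$.
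\end{proof}

A one-cylinder surface in $\HH(1,1)$ has four saddle connections on each boundary component, in opposite cyclic orders because of the hyperelliptic involution. It is therefore presented by a decagon with $e_1,\ldots,e_4$ parallel. In particular it has a convex presentation.

We also note that {\em an arithmetic surface with $n$ odd and $\iota=0$ has no one-cylinder presentation}. Indeed, if the parallel edges $e_1,\ldots,e_4$ are not even, they are congruent modulo $2L$. Then the image of $\Lambda$ in $L/2L$ is generated by $e_4+e_5$, and $n$ is even.

For $d,n\geq2$ and $x=m/n\in(0,1)$ in lowest terms, the one-cylinder decagon
\begin{equation}\label{eq: one cylinder}
(1-x,0),\quad(x,0),\quad(1-x,0),\quad(d-2+x,0),\quad(-x,1)
\end{equation}
has invariants $d$ and $n$. Let $n$ be odd. For $m=1$ it has two even edges if $d$ is even, and three if $d$ is odd. For $m=2$ and $d$ odd it has one.

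\begin{proof}[Proof of (i)]
By Theorem \ref{thm: strict}, only the types in \eqref{eq: list} need to be considered. Those with $n\geq2$ are realized by \eqref{eq: one cylinder}.

Let $n=1$. Take $e_5=(0,1)$, and horizontal edges $e_1,\ldots,e_4$. The lengths $(1,1,2,d-4)$ give $\iota=1$ for odd $d$ and $\iota=2$ for even $d$. The lengths $(1,2,2,d-5)$ give $\iota=3$ for odd $d\geq7$. For $j\geq0$, the decagon
$$(1,0),\quad(1,0),\quad(1,1),\quad(0,1),\quad(-j,1)$$
has type $(8+2j,1,0)$.

This leaves $(6,1,0)$, which has no one-cylinder presentation. A decagon with integer edges, no three of them parallel, has all five $\gamma_j$ and at least three $c_j$ positive. So its area is at least $8$. By Proposition \ref{prop: dichotomy}, the orbit of type $(6,1,0)$ has no convex presentation.
\end{proof}

\begin{proof}[Proof of (ii)]
The first statement follows from Propositions \ref{prop: five} and \ref{prop: dichotomy}. For the second, the computation of $\iota$ for the surfaces \eqref{eq: normal form} is valid for all $d\geq2$. So by Theorem \ref{thm: Duryev}, the description of types and orbits in Proposition \ref{prop: orbits} also holds for $d\le4$ and $n\geq2$. The decagons \eqref{eq: one cylinder} realize all these types except those with $n$ odd and $\iota=0$, which have no one-cylinder presentation. The only orbit with $n=1$ is that of $T(1,1,1)$, and it has $\iota=0$.
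\end{proof}

\section{Higher genus}

Apisa \cite[Theorem 1.1]{Apisa} proved that in a hyperelliptic component of genus at least three, every orbit is closed, dense, or contained in a locus of branched covers. By \cite{EMM}, every closed $G$-invariant subset of a stratum of unit area surfaces is a finite union of orbit closures.

\begin{proof}[Proof of Theorem \ref{thm: higher}]
Let $M\in\HH$, and let $M\to M'$ be a translation cover of degree $D>1$, where $M'$ has genus at least two. Every preimage of a singularity is singular. Conversely, every singularity of $M$ maps to a singularity. If not, $M$ has two singularities of angle $2\pi g$, and exactly one of them maps to a regular point, so $D\geq g$. The other is then the full preimage of the unique singularity of $M'$. This gives $2\pi g\geq6\pi D$, which is absurd. Consequently each saddle connection of $M$ is one of $D$ lifts of a saddle connection of $M'$, all with the same holonomy.

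On the other hand, an edge of a strictly convex presentation is shorter than every other saddle connection parallel to it, since the latter contains a full chord of the polygon. (This observation is from \cite[\S1]{LW}.) So $M$ has no strictly convex presentation.

For the converse, the surfaces in $\HH$ with no strictly convex presentation form a closed invariant set, and hence a finite union of orbit closures. None of these is $\HH$, because $\HH$ contains the surface of a regular polygon. By Apisa's theorem, each is a closed orbit, or consists of proper covers of surfaces of genus at least two, or consists of torus covers of bounded degree.
\end{proof}

\end{document}
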